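\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheoremstyle{num}{8pt}{8pt}{\itshape}{}{\bfseries}{.}{.5em}{(\thmnumber{#2})\thmname{ #1}}
\theoremstyle{num}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newcommand{\C}{\mathbb C}
\newcommand{\one}{\mathbf 1}
\newcommand{\g}{\mathfrak g}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fc}{\mathfrak c}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\hst}{h_{\mathrm{st}}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\scn}{\mathrm{sc}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\DM}{\mathrm{DM}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\newcommand{\head}[1]{\medskip\noindent{\bf #1.}}

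\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\LARGE\bf Mirror symmetry for the motives of\\[4pt]
Langlands dual Hitchin systems}

\medskip
{\small\begin{quote}
\noindent{\em Abstract.}
Hausel and Thaddeus conjectured that the moduli spaces of $\SL_r$- and
$\PGL_r$-Higgs bundles have the same stringy Hodge numbers, and proved
it for $r=2$ and $3$. The conjecture is now a theorem, and so is its
analogue for the motives of the total spaces. We strengthen it in two
ways at once. The groups may be any Langlands dual pair of semisimple
groups, in any degrees, and the equality of numbers becomes an
isomorphism of motives over the whole Hitchin base. Singular moduli
spaces are treated by intersection motives when the Higgs field has
poles, and by vanishing cycles when it has none. The proof rests on the
fact that algebraic correspondences between Hitchin systems are
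controlled, up to nilpotents, by the nodal cameral curves.
\end{quote}}

The Hitchin systems of two Langlands dual groups have the same base, and
their general fibers are dual abelian varieties. Hausel and Thaddeus
\cite{HT} showed this for $\SL_r$ and $\PGL_r$, and Donagi and Pantev
\cite{DP} in general. Reading it as mirror symmetry, Hausel and Thaddeus
predicted that in degrees coprime to $r$ the two moduli spaces have equal
stringy Hodge numbers, once a natural gerbe is taken into account. They
verified this in ranks $2$ and $3$.

Much more is now known about these two groups. Groechenig, Wyss and
Ziegler \cite{GWZ} proved the conjecture in every rank, and Loeser and
Wyss \cite{LW} lifted it to the Grothendieck ring of Chow motives. Maulik
and Shen \cite{MS} refined it to an isomorphism of complexes on the
Hitchin base. There are versions for intersection cohomology in other
degrees \cite{Ma,MS2}. Hoskins and Pepin Lehalleur \cite{HPL} obtained an
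isomorphism between the motives of the total spaces, by showing that these
motives are built from abelian varieties. They expected it to come from an
isomorphism of motives over the base, and observed that this would follow
if the motive of every Hitchin fiber were built from abelian varieties
too. Over the base, Maulik, Shen and Yin \cite{MSY} have shown that the
motive of the $\mathrm{GL}_r$ space is independent of the coprime degree;
see also \cite{La} for Fourier methods applied to Prym fibrations. For
other groups there is a comparison of point counts over the anisotropic
locus \cite{GWZ2}, and a cohomological conjecture of Bu, Davison,
Ib\'a\~nez N\'u\~nez, Kinjo and P\u adurariu \cite{BDIKP}.

We prove that mirror symmetry is an isomorphism of motives over the entire
Hitchin base, for every semisimple group and all degrees. For $\SL_r$ and
$\PGL_r$ this gives a relative isomorphism of the kind expected in
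\cite{HPL}. We do not determine the motives of the bad fibers. We show
instead that correspondences supported on them are nilpotent, so that
these fibers cannot prevent a correspondence from being invertible.

Outside type A the moduli spaces always contain strictly semistable
points, so one must say which motive is meant. There are three usual
remedies: to add a parabolic structure, to allow poles and use
intersection cohomology, or to use vanishing cycles. The theorem covers
all three. Its limits are these. The coefficients form a field of
characteristic zero, and the isomorphism is not canonical. For the
singular spaces without poles we claim nothing about intersection
cohomology, and we do not compare our vanishing cycles with the loop stack
construction of \cite{BDIKP}.

Several ideas are borrowed. The use of non-critical covectors is a motivic
form of the higher discriminants of Migliorini and Shende \cite{MiS}.
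Flags and generic residues are used for a similar purpose in
\cite{HMMS,MSY}. The argument of \S\ref{s:nodal} is modelled on the
classical one for Severi varieties \cite{Ha}, and that of
\S\ref{s:cycles} on Ng\^o's support theorem \cite{Ngo}. Removing poles by
vanishing cycles is due to Maulik and Shen \cite{MS}, and applying
conservativity to this problem is due to Hoskins and Pepin Lehalleur
\cite{HPL}. None of the known cases of mirror symmetry is used.

The paper runs as follows. In \S\ref{s:mot} we recall motives over a base
and give a criterion for a morphism to be invertible, and in
\S\ref{s:higgs} we recall the moduli spaces. Stringy motives are defined
in \S\ref{s:st}, which allows us to state the result, Theorem
(\ref{main}), in \S\ref{s:main}. We show in \S\ref{s:nodal} that only
nodal cameral curves matter. The fibers over them are described in
\S\ref{s:fixed}, and their top cohomology is computed in \S\ref{s:top},
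where the duality becomes visible. Finally \S\ref{s:cycles} constructs the
correspondence and completes the proof.

Throughout, varieties are quasi-projective over $\C$, and an {\em
orbifold} is a smooth separated Deligne--Mumford stack with
quasi-projective coarse space.

\section{Motives over a base}\label{s:mot}

\head{What will be assumed}
Fix a subfield $\Lambda\subset\C$. Let $\DM(V)$ be the category of
constructible motives over a variety $V$ with coefficients in $\Lambda$
\cite{CD}. It has the six operations, and a Betti realization commuting
with them \cite{Ay2}. Write $N\{k\}=N(k)[2k]$. A {\em Chow motive} over
$V$ is a direct summand of a finite sum of objects $\mu_*\one_X\{k\}$,
with $X$ smooth and $\mu:X\to V$ projective. We use the following facts.

\begin{itemize}
\item The morphisms $\mu_*\one_X\{-k\}\to\mu'_*\one_{X'}$ are the elements
of $\mathrm{CH}_{\dim X'-k}(X\times_VX')\otimes\Lambda$ \cite{Jin}. Since
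cycles have closures, a morphism of Chow motives given over an open subset
of $V$ extends to $V$.

\item One may allow $X$ to be an orbifold whose coarse space is projective
over $V$. Indeed, $\DM$ satisfies \'etale descent and the coarse space is
locally a finite quotient. So the coarse space satisfies Poincar\'e
duality, and its motive is a summand of that of a resolution.

\item The realization of a Chow motive is a sum of shifted simple perverse
sheaves, by the decomposition theorem.

\item Call a motive over $\C$ {\em abelian} if it lies in the thick
triangulated subcategory generated by Tate twists of motives of abelian
varieties. An abelian motive with zero realization is zero
\cite[Theorem 1.12]{W}.
\end{itemize}

Let $N$ be a Chow motive and $i:Z\to V$ an irreducible closed subvariety.
There is a natural morphism
\begin{equation}\label{costalk}
i^!N\longrightarrow i^*N.
\end{equation}
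Let $\Sigma_Z(N)$ be its image on the cohomology sheaves of the
realization, viewed as a graded local system on a small dense open subset
of $Z$. An intersection complex whose support strictly contains $Z$
contributes nothing to this image. So $\Sigma_Z(N)$ records precisely the
summands of the realization with support $Z$. A morphism which is
invertible on every $\Sigma_Z$ is invertible on perverse cohomology, and
therefore has invertible realization.

\head{Negligible subvarieties}
Say that $Z$ is {\em negligible} for $N$ if (\ref{costalk}) vanishes, as a
morphism of motives, on a dense open subset of $Z$. This property passes to
summands of $N$, and implies $\Sigma_Z(N)=0$. Say that $N$ is {\em minimal
over} an open set $U\subset V$ if every $Z$ disjoint from $U$ is negligible
for $N$.

\begin{lem}\label{crit}
Suppose that, after shrinking $V$ about the generic point of $Z$, each
connected component of $\mu^{-1}(Z)$ has a Zariski neighborhood in $X$
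carrying a function which vanishes on that component and has no critical
points. Then $Z$ is negligible for $\mu_*\one_X$.
\end{lem}

\begin{proof}
Let $w$ be the inclusion of the component in its neighborhood, and $k$ that
of the zero locus of the function. Then $w^!\one\to w^*\one$ factors
through the restriction of $k^!\one\to k^*\one$. By purity, this last
morphism is the first Chern class of the normal bundle of $k$, and that
bundle is trivial. Now push forward and use base change.
\end{proof}

\begin{lem}\label{nil}
Let $N$ and $N'$ be minimal over $U$. Then a morphism $N\to N'$ which is
invertible over $U$ is invertible. In particular $N|_U\cong N'|_U$ implies
$N\cong N'$. Moreover, every summand of $N|_U$ extends to a summand of $N$.
\end{lem}

\begin{proof}
Suppose first that $i^!N\to i^*N$ vanishes for the inclusion $i$ of the
whole complement of $U$. An endomorphism which is zero over $U$ factors as
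$$N\to i_*i^*N\to i_*i^!N\to N,$$
so the product of two such is zero. In general, Noetherian induction gives
a finite chain of open sets from $U$ to $V$ in which every step is of this
kind. Hence the surjection $\End N\to\End N|_U$ has nilpotent kernel, and
likewise for $N'$. So idempotents lift. If $\alpha:N\to N'$ is invertible
over $U$, extend its inverse to some $\beta$. Then $\alpha\beta$ and
$\beta\alpha$ are unipotent, so $\alpha$ is invertible.
\end{proof}

A minimal extension is thus unique up to isomorphism when it exists. It is
an intermediate extension in the spirit of Wildeshaus \cite{W2}.

\begin{prop}\label{cons}
Let $N,N'$ be Chow motives over $V$. Suppose that for each $Z$, either $Z$
is negligible for both, or both have abelian stalks at the general point of
$Z(\C)$. Then a morphism $\alpha:N\to N'$ which is invertible on every
$\Sigma_Z$ is an isomorphism.
\end{prop}

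\begin{proof}
Let $U$ be the largest open set over which $\alpha$ is invertible, and
suppose its complement has a component $Z$. Shrink $V$ so that $Z$ is the
whole complement. If $Z$ is negligible, shrink further so that
(\ref{costalk}) vanishes on all of $Z$ for both motives. Then Lemma
(\ref{nil}) shows that $\alpha$ is invertible, a contradiction.

Otherwise, descend all the data to a countable subfield of $\C$, and choose
$a\in Z(\C)$ lying over the generic point of the descended $Z$. The stalk
at $a$ of the cone of $\alpha$ is abelian and has zero realization, so it
is zero. Extension of fields is conservative with rational coefficients,
and a constructible motive which vanishes at a generic point vanishes near
it \cite{CD}. So the cone vanishes on a dense open subset of $Z$, again a
contradiction.
\end{proof}

\section{Higgs bundles and cameral curves}\label{s:higgs}

\head{The moduli spaces}
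Let $C$ be a smooth projective curve of genus $g\ge2$, with canonical
bundle $K$ and basepoint $c$. Let $G$ be a connected semisimple group with
Lie algebra $\g$, maximal torus $T$, Cartan subalgebra $\ft$ and Weyl group
$W$. Write $G_\ad$ and $G_\scn$ for its adjoint and simply connected forms.
Let $Q\subset\Pi$ be the root and weight lattices, and
$Q^\vee\subset\Pi^\vee$ the coroot and coweight lattices. A hat marks the
corresponding object for the Langlands dual $\hat G$. Fix
$$d\in\Pi^\vee/Q^\vee=\pi_1(G_\ad),\qquad e\in\Pi/Q=\pi_1(\hat G_\ad).$$
Thus $e$ is a character of the center of $G_\scn$, and $d$ is one of the
center of $\hat G_\scn$. Let $\Lambda$ be the field generated by the values
of these two characters.

Let $L$ be a line bundle on $C$. Define $M=M^d(G)$ to be the stack of
semistable pairs $(E,\phi)$, where $E$ is a $G_\ad$-bundle of degree
$d+(\deg L)\rho^\vee$ and $\phi\in H^0(\ad\,E\otimes L)$, together with an
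isomorphism class of liftings of $E|_{C\setminus c}$ to $G$. Here
$\rho^\vee$ is half the sum of the positive coroots. The shift puts the
Hitchin section in $M^0(G)$, and disappears when $\deg L$ is even. The
liftings make $M^d(G)$ a Galois cover of $M^d(G_\ad)$ with group
$H^1(C,Z(G))$. For $L=K$, $d$ coprime to $r$, and $G=\SL_r$ or $\PGL_r$,
these are the Dolbeault spaces of \cite{HT}.

\head{The Hitchin base}
Let $\chi:\ft\to\fc=\ft/W$ be the quotient. The Hitchin map $\mu$ takes
values in $V=H^0(C,(\ft\otimes L)/W)$, and $M$ has a good moduli space
which is projective over $V$ \cite{Sch}. The Killing form identifies $V$
with the Hitchin base for $\hat G$.

If $a\in V$ is generically regular, it pulls $\chi$ back to a reduced cover
of $C$, the {\em cameral curve}. Let $\pi:\tilde C\to C$ be its
normalization, and $\xi$ the tautological $W$-equivariant section of
$\ft\otimes\pi^*L$. Let $W_a\subset W$ be the stabilizer of a connected
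component of $\tilde C$. Call $x\in C$ {\em special} if $a(x)$ is not
regular.

Unless we say otherwise, $L=K(D)$, where $D$ is reduced and $\deg D\ge2$.
Taking residues gives a map $V\to\fc^D$. Let $V^\circ\subset V$ be the set
where no point of $D$ is special and $\ft^{W_a}=0$. It is open, and every
Higgs bundle over it is stable, with finite automorphism group
\cite[\S\S4.11, 6.1]{Ngo}.

\begin{lem}\label{generic}
A subvariety of $V$ which dominates $\fc^D$ meets $V^\circ$.
\end{lem}

\begin{proof}
It contains a point $a$ whose residues lift to a point of $\ft^D$ on no
rational hyperplane. These residues are regular. If $\ft^{W_a}\ne0$, there
is a nonzero $W_a$-invariant weight $\lambda$, and $\lambda(\xi)$ descends
from a component of $\tilde C$ to a section of $K(D)$. The residue theorem
then puts our point on a rational hyperplane.
\end{proof}

\head{Parabolic structures}
Let $S\subset C$ be finite. Consider points of $M$ together with a Borel
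reduction of $E_x$ preserved by $\phi(x)$, for each $x\in S$. They form a
stack which is projective over $M$. Regular dominant weights $\lambda_x$
define a relatively ample line bundle on it. Choose them {\em generic}:
$\sum_x\langle\lambda_x,w_x\varpi\rangle\ne0$ for all $w_x\in W$ and all
fundamental coweights $\varpi$. Let $M_S$ be the semistable locus, in the
sense of geometric invariant theory relative to the good moduli space of
$M$. This is the space of parabolic Higgs bundles with small generic
weights. Its good moduli space is projective over
$V_S=V\times_{\fc^S}\ft^S$. We put $M_\emptyset=M$. If $S\subset D$, then
over $V^\circ$ the stack $M_S$ is just the pullback of $M$ by the \'etale
cover $V_S^\circ\to V^\circ$.

\begin{lem}\label{def}
{\rm(i)} If $S\ne\emptyset$, then $M_S$ has finite stabilizers.
{\rm(ii)} Let $L=K(S+D')$, with $D'\ge0$ disjoint from $S$. Consider Higgs
bundles with invariant Borel reductions along $S$ and a trivialization
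along $D'$. The eigenvalues along $S$ and the polar part along $D'$ define
a map to $\ft^S\times H^0(\g\otimes L|_{D'})$. This map is smooth wherever
the object without its trivialization has finite stabilizer. If $D'=0$,
its fibers there are symplectic.
\end{lem}

\begin{proof}
(i) It suffices to treat closed points, whose stabilizers are reductive. A
$\C^\times$ in such a stabilizer reduces all the data to a proper Levi
subgroup. The center of that subgroup then acts by automorphisms, and
contains a conjugate of some $\varpi$. By semistability this cocharacter
has weight zero on the line bundle, contrary to genericity.

(ii) Let $\mathfrak b,\mathfrak n\subset\ad\,E$ be the subsheaves of
sections whose values along $S$ lie in the Borel subalgebras and in their
nilradicals. Deformations relative to the map are governed by the complex
$\ad\,\phi:\mathfrak b(-D')\to\mathfrak n\otimes K(S)$. Its Serre dual is
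$\mathfrak b\to\mathfrak n\otimes L$, whose $\mathbb H^0$ is the Lie
algebra of the stabilizer. So the obstruction space vanishes. If $D'=0$,
the complex is self-dual, and Serre duality gives the usual symplectic
form.
\end{proof}

So $M_S$ is an orbifold whenever $S\ne\emptyset$. So is $M$, when
$G_\ad=\PGL_r$, $\deg L$ is even and $d$ is coprime to $r$.

\section{Stringy motives}\label{s:st}

\head{Orbifolds}
Suppose $M_S$ is an orbifold. Let $X$ parametrize a point of $M_S$, an
automorphism $\gamma$ of it, and a lifting of
$\gamma(c)\in\mathrm{Aut}(E_c)\cong G_\ad$ to the simply connected cover.
It is an orbifold, and a $Z(G_\scn)$-torsor over the inertia stack. This
torsor is the transgression of the gerbe $B$ of liftings of $E_c$ to
$G_\scn$. If $\gamma$ has eigenvalues $\exp(2\pi iw_j)$ on the tangent
space of $M_S$, with $0\le w_j<1$, let $F=\sum w_j$. This is the fermionic
shift. It is locally constant on $X$, and we shall see that it is an
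integer. Define the {\em stringy motive}
\begin{equation}\label{defst}
\hst^e(M_S)=\big(\mu_*\one_X\{-F\}\big)_e\ \in\ \DM(V_S),
\end{equation}
where the subscript denotes the part on which $Z(G_\scn)$ acts by $e$.
For a global quotient by a finite group, the compactly supported cohomology
of this motive has as its $E$-polynomial the polynomial
$E_{\mathrm{st}}^{B^e}$ of \cite[(4.1)]{HT}. If $M$ is not an orbifold,
(\ref{defst}) still makes sense over $V^\circ$.

\begin{prop}\label{minimal}
Let $S\subset D$. If $M_S$ is an orbifold, then $\hst^e(M_S)$ is minimal
over $V_S^\circ$. In every case, $\hst^e(M|_{V^\circ})$ has a minimal
extension to $V$.
\end{prop}

\begin{proof}
If $M_S$ is an orbifold, let $\tilde M$ be obtained from it by adding
arbitrary invariant Borel reductions along $D\setminus S$. Otherwise
$S=\emptyset$, and we let $\tilde M=M_D$. Form $\tilde X$ from $\tilde M$
as above. By Lemma (\ref{def}), $\tilde M\to\ft^D$ is smooth with
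symplectic fibers. Hence $\tilde X\to\ft^D$ is smooth, and $F$ is an
integer on $\tilde X$, equal to half the codimension of the fixed locus.

Let $Z\subset V_S$ be disjoint from $V_S^\circ$. After shrinking about its
generic point, its inverse image in $V_D$ is a disjoint union of
irreducible varieties $Z_j$, each dominating $Z$. By Lemma (\ref{generic})
no $Z_j$ dominates $\ft^D$. So there is a function on $\ft^D$ which
vanishes on the image of $Z_j$ and has nonzero differential at its generic
point. Pulled back to $\tilde X$, these functions satisfy the hypothesis of
Lemma (\ref{crit}). Thus $\hst^e(\tilde M)$, pushed forward to $V_S$, is
minimal over $V_S^\circ$.

Over $V_S^\circ$ the map $\tilde X\to X$ is a finite \'etale cover, so the
stringy motive of $M_S$ is there a summand of that of $\tilde M$. For
$S=\emptyset$, Lemma (\ref{nil}) extends this summand, which proves the
second assertion.

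If $M_S$ is an orbifold, $\tilde X\to X$ is defined everywhere and is
proper. It is also surjective. Indeed, a Borel subgroup of the connected
centralizer of $\gamma(x)$ can be chosen tangent to $\phi(x)$; it contains
$\gamma(x)$, and lies in a Borel subgroup of $G_\ad$. Every component of
$\tilde X$ dominates $\ft^D$, so meets the part over $V_S^\circ$. Hence the
map is generically finite on each component and preserves $F$. Pullback and
push-forward then exhibit $\hst^e(M_S)$ as a summand of $\hst^e(\tilde M)$.
\end{proof}

\head{Singular spaces}
When $M$ is not an orbifold, define $\hst^e(M)$ to be this minimal
extension. It is a stringy form of intersection cohomology. For instance,
take the intersection complex of the closure of $M|_{V^\circ}$ in the good
moduli space. Its direct image on $V$ is a summand of the direct image from
$\tilde M$, so has no support outside $V^\circ$. It is therefore the
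realization of the sector $\gamma=1$.

\head{Removing the poles}
Let $M_S^K$ and $V_S^K$ be the moduli stack and base for the line bundle
$K(S)$, where $c\notin S$. They are closed in the corresponding spaces
$M_S$ and $V_S$ for $L=K(S+2gc)$. Since $|2gc|$ has no base points,
$L\cong K(D)$ for a reduced $D\supset S$, so all the above applies to $L$.

Choose a coordinate $z$ at $c$, and let $f$ be the coefficient of
$z^{-2g-1}dz^2$ in $\frac12(\phi,\phi)$. This is a function on $V_S$. Let
$\Phi_f$ be the fiber of the map from restriction to Ayoub's nearby cycles
\cite{Ay}. It commutes with proper push-forward, smooth pullback and
realization. It kills $\one$ where $f$ has no critical point, and is the
identity if $f=0$. For a nondegenerate quadratic form, $\Phi_f\one$ is a
Tate motive at the origin. The appendix on vanishing cycles in \cite{HPL}
treats these facts, on stacks as well. Put
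$$\Phi(N)=\Phi_f(N)\{g\dim G\}\big|_{V_S^K}.$$

\begin{prop}\label{van}
If $M_S$ is an orbifold, then $\Phi\,\hst^e(M_S)\cong\hst^e(M_S^K)$, the
latter being defined by {\rm(\ref{defst})}.
\end{prop}

\begin{proof}
On a component of $X$, the automorphism $\gamma$ is pointwise conjugate to
a fixed $s\in T_\ad$. Trivialize $E$ along $2gc$ so that $\gamma=s$ there.
The polar part $\sum_{j=1}^{2g}\phi_jz^{-j}dz$ then has coefficients in the
fixed subalgebra $\g^s$. Taking invariants in Lemma (\ref{def})(ii), we see
that these coefficients define a smooth map from the space of such
trivializations to $(\g^s)^{2g}$. Also
$$f=\sum_{j=1}^g(\phi_j,\phi_{2g+1-j}).$$
Let $X^K\subset X'\subset X$ be the loci where the pole at $c$ has order
$0$ and at most $g$. In the smooth topology they are modelled on
$\{0\}\subset\{x=0\}\subset\C^k\times\C^k$, with $f=x\cdot y$ and
$k=g\dim\g^s$.

So $\Phi_f\one_X$ is supported on $X^K$. As $f$ vanishes on $X'$, the Gysin
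morphism of $X'\subset X$ induces a morphism
$\one_{X^K}\{-k\}\to\Phi_f\one_X$, which is compatible with the action of
$Z(G_\scn)$. We check in the model that it is invertible. Both sides are
then Tate motives, so we may pass to the realization, which is
$$H^*(\C^{2k},\{x\ne0\})\longrightarrow H^*(\C^{2k},\{x\cdot y=1\}).$$
This is an isomorphism, because both subspaces are affine bundles over
$\C^k\setminus0$.

Finally, the normal space $\g^{2g}$ of $M_S^K$ in $M_S$ contributes
$g(\dim\g-\dim\g^s)$ to $F$. Added to $k$, this gives the twist
$g\dim G$.
\end{proof}

When $M$ is not an orbifold, we take $\Phi\,\hst^e(M)$ as the definition of
$\hst^e(M^K)$. This follows the description of BPS cohomology by vanishing
cycles in \cite{KK}.

\section{The main theorem}\label{s:main}

\begin{thm}\label{main}
Let $G$ be any connected semisimple group, and let $d,e$ be arbitrary.
There is an isomorphism
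$$\hst^e\big(M^d(G)\big)\ \cong\ \hst^d\big(M^e(\hat G)\big)$$
of motives over the whole Hitchin base, for each of the following kinds of
moduli space:
\begin{itemize}
\item[\rm(i)] Higgs bundles twisted by $K(D)$, with $D$ reduced of degree
at least $2$;
\item[\rm(ii)] Higgs bundles twisted by $K$;
\item[\rm(iii)] parabolic Higgs bundles twisted by $K(S)$, with
$S\ne\emptyset$, small generic weights, and any prescribed eigenvalues
$\tau\in\ft^S$ of the residues.
\end{itemize}
\end{thm}

In case (iii) both spaces are symplectic orbifolds, whatever $G$ may be.
The same is true in case (ii) when $G_\ad=\PGL_r$ and $d,e$ are coprime to
$r$. In these cases, and in case (i), both sides are Chow motives, so the
isomorphism is given by an algebraic cycle.

Pushing forward to a point shows that the stringy Chow groups and the
stringy Hodge numbers agree. Restricting to a point of the base compares
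the two fibers, however singular they are. For $G=\SL_r$ we recover
Conjecture (5.1) of \cite{HT} in every rank, since the de Rham and
Dolbeault polynomials coincide \cite[\S6]{HT}.

Nearly all the work is in case (i). From now on, write $N$ and $\hat N$ for
its two sides. We shall build a morphism $N\to\hat N$ to which Proposition
(\ref{cons}) applies.

\section{Reduction to nodal cameral curves}\label{s:nodal}

Let $x$ be a special point, with local coordinate $z$. Suppose that only
one pair of roots $\pm\alpha$ vanishes on $\xi$ at a point above $x$. Then
$\alpha(\xi)^2$ is a function of $z$. Call $x$ a {\em branch point} if this
function has a simple zero, and a {\em node} if it has a double zero. At a
node, $\pi$ is unramified.

Call an irreducible closed $Z\subset V$ {\em nodal} if its general point
$a$ has the following properties: $a\in V^\circ$; the point $c$ is not
special; every special point is a branch point or a node; the number $n$ of
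nodes equals the codimension of $Z$; and $T_aZ$ lies in the image of $d\mu$
at every point over $a$, for both $G$ and $\hat G$.

\begin{prop}\label{nodal}
If $Z$ is not nodal, it is negligible for both $N$ and $\hat N$.
\end{prop}

\begin{proof}
By Proposition (\ref{minimal}) we may assume that $Z$ meets $V^\circ$. For
$a\in V^\circ$ put
$$\cE_a=\pi_*\big(\ft\otimes K_{\tilde C}(\pi^*D)\big)^W.$$
Its sections are the equivariant sections $\eta$ of $\ft\otimes\pi^*L$
having poles of order less than $m$ at the points of ramification index
$m$. Since $\deg D\ge2$, we have $H^1(\cE_a(-x))=0$ for all $x\in C$. So
$\cE_a$ is globally generated, and $H^1(\cE_a)=0$. A $W$-invariant function
with poles of these orders is regular. Hence $\eta\mapsto d\chi_\xi(\eta)$
embeds $H^0(\cE_a)$ in $T_aV$. This subspace is the same for $G$ and
$\hat G$.

We claim that it lies in the image of $d\mu$ at every $(E,\phi)$ over $a$.
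Let $\mathfrak k$ and $\mathfrak q$ be the kernel and cokernel of
$\ad\,\phi:\ad\,E\to\ad\,E\otimes L$. There is an exact sequence
\begin{equation}\label{tangent}
0\to H^1(\mathfrak k)\to T_{(E,\phi)}M\to H^0(\mathfrak q)\to0.
\end{equation}
The Killing form identifies $\mathfrak q$ modulo torsion with
$\mathfrak k^*\otimes L$. So the tangent space surjects onto
$H^0(\mathfrak k^*\otimes L)$, and $d\mu$ is this surjection followed by
$d\chi_\xi$. A local section of $\mathfrak k$ defines an equivariant
$\ft$-valued function on $\tilde C$ away from the special points. This
function is regular everywhere, as its invariant polynomials are. Its
pairing with a section of $\cE_a$ is therefore regular. Thus
$\cE_a\subset\mathfrak k^*\otimes L$, which proves the claim. The claim
holds on $X$ as well, since $d\mu$ is $\gamma$-invariant and so has the
same image on the $\gamma$-fixed subspace.

Suppose $H^0(\cE_a)\not\subset T_aZ$ at some smooth point $a$ of
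$Z\cap V^\circ$. Choose a function vanishing on $Z$ whose differential at
$a$ is nonzero on $H^0(\cE_a)$. Its pullback to $X$ has no critical point
over $a$, and by properness none over a neighborhood of $a$. So $Z$ is
negligible on both sides, by Lemma (\ref{crit}).

Now suppose $H^0(\cE_a)\subset T_aZ$ at all such points. We show that $Z$
is nodal. Near a general $a\in Z$, the curves $\tilde C$ form a smooth
family. The special points move holomorphically, and the ramification
indices and vanishing roots above them are constant. Fix a point above a
special point $x$, with index $m$. Then $u=(z-x)^{1/m}$ is a coordinate
there, and $\xi$ is holomorphic in $u$ and $a$. Differentiate along a
tangent vector to $Z$, keeping $z$ fixed. We find that this vector is
$d\chi_\xi(\eta)$, where
\begin{equation}\label{eta}
\eta=\dot\xi-\dot x\,\frac{\partial\xi}{\partial z},
\end{equation}
and the dot denotes the derivative with $u$ fixed. This $\eta$ has a pole
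of order less than $m$. Hence $T_aZ=H^0(\cE_a)$.

Let $\ft'\ne0$ be the quotient of $\ft$ by the common kernel of the roots
vanishing at our point. Project $\eta$ to $\ft'$ and keep only the terms in
$u^{1-m},\dots,u^0$. For a local section of $\cE_a$, the $m$ coefficients
range independently over the $m$ eigenspaces of the local monodromy on
$\ft'$. By global generation, $H^0(\cE_a)$ therefore maps onto a space of
dimension $\dim\ft'$. But the projection of $\dot\xi$ vanishes at $u=0$. So
by (\ref{eta}) the image is spanned by the single vector coming from
$\partial\xi/\partial z$.

This has three consequences. First, $\dim\ft'=1$, so only one pair
$\pm\alpha$ vanishes. Second, $\alpha(\xi)$ has order at most $1$ in $z$,
so $x$ is a branch point or a node. Third, $\dot x\ne0$ for some tangent
vector, so $x\ne c$ for general $a$.

Finally, local coordinates on $\fc$ are given by $\alpha^2$ and the linear
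functions fixed by the reflection in $\alpha$. The derivative of $\alpha^2$
along $\eta$ is $2\alpha(\xi)\alpha(\eta)$. So $d\chi_\xi$, as a map of
sheaves on $C$, is an isomorphism except at the nodes, where its cokernel
has length one. Since $H^1(\cE_a)=0$, the codimension of $Z$ is $n$.
\end{proof}

\section{Fixed points in a nodal fiber}\label{s:fixed}

Let $a$ be a general point of a nodal $Z$, with $n$ nodes. Choose a point
of $\tilde C$ over $c$. This singles out a component of $\tilde C$, and so
a subgroup $W_a$. Call a root a {\em branch root} if it vanishes at a point
of this component above a branch point. Define finite groups
\begin{align*}
\Gamma_a&=\{s\in T^{W_a}:\alpha(s)=1\text{ for all branch roots }\alpha\}/Z(G)
\ \subset\Hom(Q,\C^\times),\\
\hat\Gamma_a&=\{\kappa\in\hat T^{W_a}:\kappa(\alpha^\vee)=1\text{ for all
branch roots }\alpha\}/Z(\hat G)\ \subset\Hom(Q^\vee,\C^\times).
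\end{align*}
Langlands duality exchanges them. Near a node $x$ the cover $\tilde C$ is
trivial, and we let $R_x$ be the set of the two opposite roots vanishing
there. For $\alpha\in R_x$, the numbers $\alpha(s)$ and
$\kappa(\alpha^\vee)$ may be computed on any sheet of the chosen component.
By $W_a$-invariance the sheet does not matter.

Near $c$, a Higgs bundle over $a$ reduces canonically to the torus. So it
can be modified at $c$ by any $\nu\in\Pi^\vee$. This adds $\nu$ to the
degree and changes nothing over $C\setminus c$. Hence, for every $d$, the
fiber $M_a$ is isomorphic to the stack of topologically trivial $G$-Higgs
bundles over $a$, with central automorphisms disregarded. We may therefore
use the following results of Ng\^o \cite{Ngo}. They are stated there in
large characteristic, with proofs valid over $\C$.

\begin{itemize}
\item The torsors of degree zero for the regular centralizer form a smooth
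commutative group stack $P$ over $V^\circ$, which acts on $M$ (\S4.3). The
coarse space $P_a^0$ of the identity component of $P_a$ is an extension of
an abelian variety $\cA_a$ by a torus of dimension $n$. The variety $\cA_a$
is naturally isogenous to the identity component of
$(\mathrm{Jac}\,\tilde C\otimes Q^\vee)^W$ (\S\S4.8, 8.3).

\item The group $\pi_0(P_a)$ is the quotient of $Q^\vee$ whose character
group is $\hat\Gamma_a$. Modification by $q\in Q^\vee$ at an unramified
point of the chosen component lies in the class of $q$ (\S4.10).

\item A Higgs field over $a$ is regular except at some set $I$ of nodes,
near each of which it can be diagonalized. Those with a given $I$ form one
$P_a$-orbit, the quotient of $P_a$ by a torus of dimension $|I|$. Its
closure is the union of the orbits with $I'\supset I$. The $\C^\times$
attached to a node $x$ moves a Higgs bundle regular at $x$ along a line.
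The two ends of this line are non-regular at $x$, are labelled by $R_x$,
and differ by the modification at $x$ by a coroot $\pm\alpha^\vee$, where
$\alpha\in R_x$. (This is the product formula of \S4.15, combined with the
affine Springer fibers of \S8.3.)
\end{itemize}

Let $b=\dim\cA_a$. Then $b+n$ is the relative dimension of $\mu$, so is
independent of $Z$. Since $Q^\vee$ and $Q$ are rationally isomorphic as
$W$-modules, $\cA_a$ and $\hat\cA_a$ are isogenous, naturally in $a$.

For $s\in\Gamma_a$, let $I(s)$ be the set of nodes at which
$\alpha(s)\ne1$.

\begin{prop}\label{fixed}
The fiber $X_a$ is the disjoint union, over $s\in\Gamma_a$ and the liftings
of $s$ to $T_\scn$, of the closure of the orbit labelled by $I(s)$. Along
this piece $F=|I(s)|$, the piece has dimension $b+n-F$, and $X$ has
dimension $\dim M-2F$. The stalk of $N$ at $a$ is abelian.
\end{prop}

\begin{proof}
Away from the special points, the automorphisms of finite order of a
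$G$-Higgs bundle over $a$ are the elements $s\in T^{W_a}$. Near a special
point the Higgs bundle reduces to the Levi subgroup with roots
$\pm\alpha$. If $\phi$ is regular there, $s$ extends exactly when it is
central in this subgroup, that is, when $\alpha(s)=1$. If $\phi$ is
diagonal, $s$ always extends. So $s$ is an automorphism exactly when its
class lies in $\Gamma_a$ and $I\supset I(s)$.

In (\ref{tangent}), $s$ acts trivially on $\mathfrak k$ and on
$\mathfrak q$ modulo torsion. The torsion of $\mathfrak q$ consists of a
copy of $\g_\alpha\oplus\g_{-\alpha}$ at each node in $I$. So the
nontrivial eigenvalues of $s$ form one pair $\alpha(s)^{\pm1}$ for each
node in $I(s)$. This gives $F$ and $\dim X$.

Lastly, the coarse space of $X_a$ is stratified by finitely many
semi-abelian varieties. These are torus bundles over abelian varieties, so
its motive is abelian.
\end{proof}

\section{Calculation of the top cohomology}\label{s:top}

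By Proposition (\ref{fixed}), the realization of $N$ has no cohomology at
$a$ above degree $2(b+n)$. Let $\cT$ be its cohomology in that degree,
viewed as a local system on a dense open subset of $Z$. The stalk of $\cT$
is the $e$-isotypic part of the space of functions on the set of
irreducible components of $X_a$. In particular $\cT$ has finite monodromy.

\begin{prop}\label{top}
For every nodal $Z$, the local systems $\cT$ and $\hat\cT$ are isomorphic.
\end{prop}

\begin{proof}
We may extend scalars to $\C$. Regard $d$ as a coset of $Q^\vee$ in
$\Pi^\vee$. For a character $\kappa$ of $Q^\vee$, let $\ell(d,\kappa)$ be
the line of functions $\psi$ on this coset with
$\psi(\nu+q)=\kappa(q)\psi(\nu)$. Define $\ell(e,s)$ in the same way, for a
character $s$ of $Q$.

Fix $s\in\Gamma_a$. A lifting of $s$ to $T_\scn$ is a character of $\Pi$
extending $s$. Its restriction to the coset $e$ is a nonzero element of
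$\ell(e,s)$. Changing the lifting by a central element $y$ multiplies this
element by $e(y)$. So the liftings contribute the line $\ell(e,s)$ to
$\cT_a$. (The opposite sign convention in (\ref{defst}) would give
$\ell(e,s^{-1})$. This makes no difference, as we shall sum over $s$ and
$I(s^{-1})=I(s)$.)

The components of the orbit labelled by $I(s)$ form a torsor for
$\pi_0(P_a)$. The functions on them are therefore a sum of lines, one for
each $\kappa\in\hat\Gamma_a$. To identify these lines, start from the
Hitchin section. It is everywhere regular, and its underlying bundle does
not depend on $a$, so we can fix a lifting to $G$ over $C\setminus c$ once
and for all. At each node $x\in I(s)$, move it to one of the two ends of
its line. Then modify it at $c$ by some $\nu\in d$. This defines a
surjection
$$d\times\prod_{x\in I(s)}R_x\ \longrightarrow\
\{\text{components of the orbit}\}.$$
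Adding $q\in Q^\vee$ to $\nu$ translates the image by $q$, and changing the
end at $x$ translates it by the corresponding coroot. Pulling back
functions thus identifies the line for $\kappa$ with
$\ell(d,\kappa)\otimes\bigotimes_{x\in I(s)}\ell_x$. Here $\ell_x$ is the
line of functions on $R_x$ with
$\psi(\alpha)=\kappa(\alpha^\vee)\psi(-\alpha)$.

Most of the $\ell_x$ are canonically trivial. If $\kappa(\alpha^\vee)=1$,
then $\ell_x$ consists of the constants. If the pair
$(\alpha(s),\kappa(\alpha^\vee))$ is not its own inverse, then it
distinguishes $\alpha$ from $-\alpha$. Choosing in advance one member of
each set of two mutually inverse pairs, we trivialize $\ell_x$ by
evaluating at the corresponding root. Since $\alpha(s)\ne1$, the only case
left is $\alpha(s)=\kappa(\alpha^\vee)=-1$. Then $\ell_x$ is the line $o_x$
of odd functions on $R_x$. We conclude that
\begin{equation}\label{formula}
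\cT_a\ =\ \bigoplus_{s\in\Gamma_a,\ \kappa\in\hat\Gamma_a}
\ell(e,s)\otimes\ell(d,\kappa)\otimes
\bigotimes_{x\,:\,\alpha(s)=\kappa(\alpha^\vee)=-1}o_x.
\end{equation}
Every step varies continuously with $a$, and is equivariant for $W$ when
the point over $c$ is changed. So (\ref{formula}) describes $\cT$ as a
local system. Its right-hand side is unchanged when $G,d,s,\alpha$ are
exchanged with $\hat G,e,\kappa,\alpha^\vee$.
\end{proof}

\section{Construction of the correspondence}\label{s:cycles}

Let $i:Z\to V$ be nodal. We shrink $Z$ freely. The $\cA_a$ then form an
abelian scheme over $Z$, whose motive we call $h(\cA)$. A local system with
finite monodromy will also be regarded as an Artin motive.

\begin{prop}\label{string}
The part $\cL$ of $\Sigma_Z(N)$ in degree $2n$ has finite monodromy. There
are morphisms of motives
$$i^*N\stackrel{u}{\longrightarrow}h(\cA)\otimes\cL\{-n\}
\stackrel{v}{\longrightarrow}i^!N$$
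such that, on realizations, $u$ restricts to an isomorphism on
$\Sigma_Z(N)$, and $v$ induces an isomorphism onto $\Sigma_Z(N)$.
\end{prop}

\begin{proof}
Let $\Delta$ be a small ball of dimension $n$, transverse to $Z$ at a
general point $a$. It is transverse to $\mu$, so its inverse image
$X_\Delta$ is a complex orbifold. The stalk $\Sigma$ of $\Sigma_Z(N)$ is
the $e$-isotypic part of the image of
$$H^{*-2F}(X_\Delta,X_\Delta\setminus X_a)\longrightarrow
H^{*-2F}(X_\Delta)=H^{*-2F}(X_a).$$
By duality, the source is the homology of $X_a$. By Proposition
(\ref{fixed}), $X_a$ and $X_\Delta$ have dimensions $b+n-F$ and
$b+2n-2F$. So the source vanishes below degree $2n$, where it is spanned by
the classes of the components of $X_a$. The target vanishes above degree
$2n+2b$. Thus $\Sigma$ lies in degrees $2n$ to $2n+2b$, and $\cL$ has
finite monodromy.

Choose $\lambda_1,\dots,\lambda_{2b}\in H_1(P_a^0,\mathbb Z)$ projecting to
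a basis of $H_1(\cA_a,\mathbb Q)$. As elements of the kernel of the
exponential map, they extend over $\Delta$. So they give commuting circle
actions on the coarse spaces of $M_\Delta$ and $X_\Delta$, and hence
anticommuting derivations $\iota_j$ of degree $-1$ on cohomology. Let
$\theta$ be a relatively ample class on $M_\Delta$. The matrix
$\iota_j\iota_k\theta$ is locally constant. It is invertible, because each
connected component of $M_a$ contains a closed orbit of $P_a^0$, and this
orbit is isogenous to $\cA_a$ and polarized by $\theta$. So suitable linear
combinations $\omega_k\in H^1(M_\Delta)$ of the $\iota_j\theta$ satisfy
$\iota_j\omega_k=\delta_{jk}$. They vanish on loops in the torus of
$P_a^0$, as one again sees on a closed orbit. Hence along every orbit they
are the pullbacks of the dual basis of $H^1(\cA_a)$.

The $\iota_j$ and $\omega_k$ make $\Sigma$ a graded module over a Clifford
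algebra. So $\Sigma$ is free over the exterior algebra on the $\omega_k$,
which we identify with $H^*(\cA_a)$. In view of its range of degrees,
\begin{equation}\label{free}
\Sigma=H^*(\cA_a)\otimes\cL_a.
\end{equation}

For each component $Y$ of $X_a$, choose a point $y$ in its open orbit. Let
$Y'\subset\cA_a\times Y$ be the closure of the image of $P_a^0$ under
$p\mapsto(\bar p,py)$. The stabilizer of $y$ has finite image in $\cA_a$,
so $Y'\to Y$ is generically finite. Divide the cycle $Y'$ by its degree
over $Y$. On a resolution of $Y'$, the class $\omega_k$ equals the
corresponding class from $\cA_a$, since this holds on a dense open set and
restriction to such a set is injective on $H^1$. By the projection formula
our cycle therefore induces the map
$$H^*(\cA_a)\to H_*(X_a),\qquad\omega\mapsto\omega\cap[Y].$$
Its transpose $H^*(X_a)\to H^*(\cA_a)$ is linear over $H^*(\cA_a)$, and is
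evaluation on $[Y]$ in the top degree. Neither map depends on $y$.

Carry out this construction over a finite \'etale Galois cover of $Z$,
average over the Galois group, and take isotypic parts. We obtain morphisms
$$h(\cA)\otimes\cT'\{-n\}\to i^!N,\qquad i^*N\to h(\cA)\otimes\cT\{-n\},$$
where $\cT'$ is the cohomology of $i^!N$ in degree $2n$. Compose the first
with a section of the surjection $\cT'\to\cL$. By (\ref{free}), the result
is a morphism $v$ as required. On $\Sigma$ the second is linear and graded,
so by (\ref{free}) it comes from a map $\cL\to\cT$. This map is injective,
as one sees in the top degree, where it is the inclusion of that part of
$\Sigma$ in $\cT_a$. Composing with a retraction $\cT\to\cL$ gives $u$.
\end{proof}

\begin{lem}\label{match}
For every nodal $Z$, the local systems $\cL$ and $\hat\cL$ are isomorphic.
\end{lem}

\begin{proof}
Use induction on the codimension of $Z$. Let $Z'$ strictly contain $Z$. If
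$Z'$ is not nodal, then $\Sigma_{Z'}(N)$ and $\Sigma_{Z'}(\hat N)$ vanish by
Proposition (\ref{nodal}). If it is nodal, they are isomorphic by
induction, Proposition (\ref{string}), and the isogeny between $\cA$ and
$\hat\cA$. So the summands of the two realizations with support $Z'$ are
isomorphic, and they contribute equally to $\cT$ and $\hat\cT$. By
Proposition (\ref{string}), the summands with support $Z$ contribute $\cL$
and $\hat\cL$. Now use Proposition (\ref{top}) and cancel, all these local
systems being semisimple.
\end{proof}

\begin{proof}[Proof of Theorem {\rm(\ref{main})}]
Let $Z$ be nodal. Near its generic point, Proposition (\ref{string}) and
Lemma (\ref{match}) give a morphism
$$N\to i_*i^*N\stackrel{u}{\to}i_*\big(h(\cA)\otimes\cL\big)\{-n\}\cong
i_*\big(h(\hat\cA)\otimes\hat\cL\big)\{-n\}\stackrel{\hat v}{\to}
i_*i^!\hat N\to\hat N,$$
which is invertible on $\Sigma_Z$. Extend it to a morphism
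$\alpha_Z:N\to\hat N$ over $V$.

Only finitely many $Z$ have $\Sigma_Z(N)$ or $\Sigma_Z(\hat N)$ nonzero,
and all of them are nodal. Consider the linear combinations of the
corresponding $\alpha_Z$. For each such $Z$, invertibility on $\Sigma_Z$ is
a nonempty Zariski open condition on the coefficients. So some combination
$\alpha$ is invertible on every $\Sigma_Z$. By Propositions (\ref{nodal})
and (\ref{fixed}), the hypothesis of Proposition (\ref{cons}) is satisfied.
Hence $\alpha$ is an isomorphism, and (i) is proved.

For (ii), apply the functor $\Phi$ to the isomorphism (i) for $L=K(2gc)$.

For (iii), take $L=K(S+2gc)$. Pulling back (i) to $V_S^\circ$ gives an
isomorphism there between the stringy motives of $M_S$ and $\hat M_S$. Both
are minimal by Proposition (\ref{minimal}), so by Lemma (\ref{nil}) they
are isomorphic over $V_S$. Proposition (\ref{van}) then gives
$\hst^e(M_S^K)\cong\hst^d(\hat M_S^K)$. Finally, both spaces are smooth
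over $\ft^S$ by Lemma (\ref{def}). So restricting their stringy motives
over $\tau$ gives the stringy motives of their fibers over $\tau$.
\end{proof}

\end{document}
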